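# A short proof of the acyclicity threshold for random simplicial complexes, over any field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial and Peled proved that for $c<c_d^*$ the top real homology of the random complex $Y_d(n,c/n)$ is generated by boundedly many simplex boundaries. We give a short, self-contained proof that uses no spectral theory. It works over every field, which confirms their conjecture that the threshold does not depend on the coefficients.

## 1. Introduction

Fix $d\ge2$. The complex $Y_d(n,p)$ has vertex set $[n]$, a full $(d-1)$-skeleton, and each $d$-face independently with probability $p$. Let $t_d^*$ be the unique root in $(0,1)$ of $(d+1)(1-t)+(1+dt)\ln t=0$, and put
$$c_d^*=\frac{-\ln t_d^*}{(1-t_d^*)^d}.$$
A *simplex boundary* is the set of all $d+2$ $d$-faces on some $d+2$ vertices. We write a.a.s. for "with probability tending to 1 as $n\to\infty$".

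**Theorem 1.** *Let $\mathbb F$ be a field, $0<c<c_d^*$ and $Y\sim Y_d(n,c/n)$. A.a.s. the simplex boundaries in $Y$ share no $d$-faces and form a basis of $H_d(Y;\mathbb F)$. Their expected number is at most $c^{d+2}/(d+2)!$.*

For $\mathbb F=\mathbb R$ this is the main theorem of Linial and Peled [LP, Theorem 1.1]. As in [LP], the number of generators is bounded in probability; it is asymptotically Poisson. Aronshtam and Linial [AL] had shown that $c_d^*$ cannot be increased.

**Previous proofs.** The simplest proof I know of is that of [LP], presented again in the survey [LP2]. It has two parts.

The first part shows that $\dim H_d=o(n^d)$, by the method of Bordenave, Lelarge and Salez [BLS]. It needs essential self-adjointness of an unbounded Laplacian on an infinite tree, convergence of spectral measures, a resolvent recursion, and a distributional fixed-point equation. Later extensions [K, HK] also work in characteristic zero.

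The second part excludes small cycles by quoting a theorem of Aronshtam, Linial, Łuczak and Meshulam [ALLM, Theorem 4.1]. Its proof classifies the faces of every dimension up to $d-2$ as heavy or light and analyses a lexicographically ordered exploration.

**What is new.** We replace both parts.

1. For the first, we delete $(d-1)$-faces at random while raising $p$ so that the local structure stays the same. An elementary inequality about random subsets of vectors shows that, to leading order, this cannot decrease the expected Betti number. At the end almost no faces remain.
2. For the second, we remove leaves from a spanning tree and apply the Loomis–Whitney inequality.

The proof of Theorem 1 occupies Sections 2–4 and quotes no result on random complexes.

Section 5 is not needed for Theorem 1. It derives the other two theorems of [LP] over any field. It also proves the subcritical half of a conjecture of Łuczak and Peled [ŁP] on integral torsion. The positive-characteristic and torsion statements appear to be new; see [LP2] and [M], where they are discussed as open problems.

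**Borrowed ideas.** The local tree and the recursion (2) come from [ALLM]. The thinned complex is a case of the Costa–Farber model [CF]. Comparing the effects of adding a row and adding a column is in the spirit of the Aizenman–Sims–Starr scheme, used for random linear equations in [ACGM]. The bound on leaves in Section 4 is a weak form of a classical result (see [KW]).

## 2. Reduction to two propositions

A *face* is a $(d+1)$-subset of $[n]$, a *ridge* is a $d$-subset, and $N=\binom nd$. We identify a complex with its set of faces. Two faces are *adjacent* if they share a ridge, and connectivity refers to this relation. A *core* is a set of faces in which no ridge is covered exactly once. The components of a core are cores.

The cycles of $X$ are the linear relations among the vectors $\partial\sigma$, $\sigma\in X$. Let $\beta(X)=\dim H_d(X;\mathbb F)$, and let $S(X)$ be the union of the supports of all cycles. Then $S(X)$ is a core, it increases with $X$, and it has the same cycles as $X$. Deleting a face lowers $\beta$ by one if the face is in $S(X)$, and leaves $\beta$ unchanged otherwise.

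If $f$ is a function of independent bits, the derivative of $\mathbb Ef$ in the success probability of one bit is the expected change in $f$ when that bit goes from 0 to 1. For $Y\sim Y_d(n,p)$ this rule gives
$$p\,\frac{\partial}{\partial p}\mathbb E\beta(Y)=\mathbb E|S(Y)|.\tag{1}$$

The sequence
$$\lambda_0=c,\qquad \lambda_{k+1}=c(1-e^{-\lambda_k})^d\tag{2}$$
decreases to the largest solution $\lambda\ge0$ of $\lambda=c(1-e^{-\lambda})^d$. Write $x_+=\max(x,0)$ and
$$h(m)=\Big(\frac m{d+1}-1\Big)\mathbf 1_{m\ge2},\qquad
\varphi(x)=\mathbb E\,h(\mathrm{Po}(x))=\frac{x(1-e^{-x})}{d+1}-1+e^{-x}+xe^{-x}.$$

**Proposition A.** *For every $c>0$ and $Y\sim Y_d(n,c/n)$, we have $\limsup_n \mathbb E\beta(Y)/N\le\varphi(\lambda)_+$.*

**Proposition B.** *For every $c>0$ there is $\delta>0$ such that a.a.s. every nonempty connected core in $Y_d(n,c/n)$ with at most $\delta n^d$ faces is a simplex boundary.*

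*Proof of Theorem 1.* Put $\psi(x)=x/(1-e^{-x})^d$. Differentiating gives
$$(d+1)\varphi'(x)=e^{-x}(e^x-1-dx)=(1-e^{-x})^{d+1}\psi'(x).\tag{3}$$
So on $(0,\infty)$ both $\varphi$ and $\psi$ first decrease and then increase, with the same turning point. Since $\varphi(0)=0$ and $\varphi(x)\to\infty$, the function $\varphi$ has a unique positive zero $x^*$, and $\psi$ increases on $[x^*,\infty)$. Substituting $t=e^{-x}$ shows that $x^*=-\ln t_d^*$, so $c_d^*=\psi(x^*)$.

If $\varphi(\lambda)>0$, then $\lambda>x^*$ and $c=\psi(\lambda)>c_d^*$. Hence Proposition A gives $\mathbb E\beta=o(n^d)$ for every $c<c_d^*$.

Fix $c'\in(c,c_d^*)$. Since $\mathbb E|S|$ increases with $p$, integrating (1) gives
$$\ln(c'/c)\;\mathbb E|S(Y)|\le\mathbb E\beta(Y_d(n,c'/n))=o(n^d).$$
By Markov's inequality and Proposition B, a.a.s. every component of $S(Y)$ is a simplex boundary. Every simplex boundary in $Y$ lies in $S(Y)$, so it is then one of these components. A cycle restricts to a cycle on each component, and a simplex boundary carries a one-dimensional space of cycles. This gives the basis. The expected number of simplex boundaries is $\binom n{d+2}(c/n)^{d+2}\le c^{d+2}/(d+2)!$. ∎

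## 3. Proof of Proposition A

**Lemma 2.** *From a list of $\ell$ nonzero vectors, sample each independently with probability $p\in(0,1)$. Let $m$ be the size of the sample and $b$ its size minus its rank. Let $s$ be the number of sampled vectors that lie in the span of the other sampled vectors. Then*
$$\mathbb E\Big[b-\frac d{d+1}s\Big]\le\big(\mathbb E\,h(m)\big)_+ .$$

*Proof.* Generate the sample as the first $m\sim\mathrm{Bin}(\ell,p)$ terms of an independent uniform ordering of the list. Let $a_j$ be the probability that the $j$th vector is in the span of the earlier ones. By symmetry, this is also the probability that the first vector is in the span of the next $j-1$. Therefore
$$0=a_1\le a_2\le\dots\le a_\ell\le1,\qquad \mathbb E[b\mid m]=a_1+\dots+a_m,\qquad \mathbb E[s\mid m]=ma_m.$$
So the left side of the lemma equals $\sum_{j=2}^\ell a_j\gamma_j$, where
$$\gamma_j=\mathbb P(m\ge j)-\frac d{d+1}\,j\,\mathbb P(m=j).$$
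The ratio $\mathbb P(m=j+1)/\mathbb P(m=j)$ decreases in $j$, and hence so does $\mathbb P(m\ge j)/\mathbb P(m=j)$. Thus the positive $\gamma_j$ precede all the others.

Let $a$ be the largest $a_j$ with $\gamma_j>0$, or $0$ if there is none. Then $a_j\gamma_j\le a\gamma_j$ for every $j$, and so
$$\sum_{j=2}^\ell a_j\gamma_j\le a\sum_{j=2}^\ell\gamma_j=a\,\mathbb E\Big[\Big(m-1-\frac{d}{d+1}m\Big)\mathbf 1_{m\ge2}\Big]=a\,\mathbb E\,h(m).\qquad∎$$

### Step 1: thinning

Declare each ridge *open* with probability $q$ and each face *selected* with probability $p$, all independently. Let $X$ consist of the selected faces whose ridges are all open.

Fix a ridge $\tau$, and let $\mathbb E^\circ$ denote expectation given that $\tau$ is open. Let $X^\tau$ be the set of faces of $X$ not containing $\tau$, and put
$$b_\tau=\beta(X)-\beta(X^\tau),\qquad s_\tau=|\{\sigma\in S(X):\sigma\supset\tau\}|.$$
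The differentiation rule and the symmetry between ridges give
$$\frac{\partial}{\partial q}\mathbb E\beta(X)=N\,\mathbb E^\circ b_\tau,\qquad
p\,\frac{\partial}{\partial p}\mathbb E\beta(X)=\mathbb E|S(X)|=\frac{qN}{d+1}\,\mathbb E^\circ s_\tau .$$
Now set $p=c/(q^dn)$ and $B_n(q)=\mathbb E\beta(X)/N$, so that $B_n(1)=\mathbb E\beta(Y)/N$. By the chain rule,
$$B_n'(q)=\mathbb E^\circ\Big[b_\tau-\frac d{d+1}s_\tau\Big].\tag{4}$$
Given that $\tau$ is open, its degree in $X$ is $\mathrm{Bin}(n-d,c/n)$. Since $b_\tau\le\deg\tau$, we have $B_n'\le c$. We shall prove that
$$\limsup_n B_n'(q)\le\varphi(\lambda)_+\qquad\text{for each fixed }q\in(0,1].\tag{5}$$
This suffices. The bound $\beta(X)\le|X|$ gives $B_n(\varepsilon)\le c\varepsilon$. Fatou's lemma, applied to $c-B_n'$ on $[\varepsilon,1]$, then gives $\limsup_n B_n(1)\le c\varepsilon+\varphi(\lambda)_+$ for every $\varepsilon\in(0,1)$.

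### Step 2: the faces at $\tau$ that can lie in a cycle

Fix $q$ and an integer $k\ge0$, and condition on $\tau$ being open. Explore $X$ breadth first from $\tau$ for $k+1$ generations. At each ridge $\rho$, first reveal which unexamined faces $\rho\cup\{v\}$ are selected, and then which ridges of these selected faces are open.

Since $np=O(1)$, the expected number of selected faces found is $O(1)$. So a.a.s. each of them brings a vertex $v$ not met before, and their numbers at successive ridges are asymptotically independent $\mathrm{Po}(np)$ variables. The $d$ other ridges of such a face contain $v$. They are therefore new, and all are open with probability $q^d$.

As $npq^d=c$, the explored part of $X$ is a.a.s. a tree. Its law converges to that of the branching process in which each ridge has $\mathrm{Po}(c)$ child faces and each face has $d$ child ridges.

For a set of faces $Z$, call every ridge *$0$-deep in $Z$*. Call a ridge *$(j+1)$-deep in $Z$* if it lies in a face $\sigma\in Z$ whose other ridges are all $j$-deep in $Z\setminus\{\sigma\}$. Let $L$ be the set of all faces $\sigma\supset\tau$, selected or not, whose other ridges are open and $k$-deep in $X^\tau$. Put $\ell=|L|$ and $m=|L\cap X|$. Let $\mathcal G$ record all the random choices except the selection of faces containing $\tau$. We need three facts.

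**(a)** *$\mathcal G$ determines $X^\tau$ and $L$. Given $\mathcal G$, each face of $L$ is in $X$ independently with probability $p$.* This is immediate from the definitions.

**(b)** *A.a.s. every face of $S(X)$ containing $\tau$ is in $L$.* Suppose the exploration is a tree. Since $S(X)$ is a core, each child ridge of a face of $S(X)$ has a child face in $S(X)$, until the last generation is reached. So the child ridges of a face of $S(X)$ at $\tau$ are $k$-deep.

**(c)** *$p\ell\to\lambda_k$ in probability.* In the branching process, count the faces at the root whose child ridges are all $j$-deep in their own subtrees. This count is $\mathrm{Po}(\lambda_j)$. Indeed, if that holds for $j$, then a ridge is $(j+1)$-deep with probability $1-e^{-\lambda_j}$, and Poisson thinning gives (2).

Hence $m$ converges in law to $\mathrm{Po}(\lambda_k)$. Its moments also converge, because $m\le\deg\tau$. By (a),
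$$\mathbb E^\circ[p\ell]=\mathbb E^\circ m\to\lambda_k,\qquad
\mathbb E^\circ[p^2\ell(\ell-1)]=\mathbb E^\circ[m(m-1)]\to\lambda_k^2 .$$
So the variance of $p\ell$ tends to $0$, which proves (c).

### Step 3: applying the lemma

Condition on $\mathcal G$, and consider the vectors $\partial\sigma$, $\sigma\in L$, modulo the span of $\{\partial\sigma':\sigma'\in X^\tau\}$. They are nonzero, because $\partial\sigma$ has coefficient $\pm1$ at $\tau$ while every $\partial\sigma'$ has coefficient $0$ there. By (a), Lemma 2 applies to the sample $L\cap X$.

By (b), a.a.s. $X^\tau\cup(L\cap X)$ has the same cycles as $X$, and then $b=b_\tau$ and $s=s_\tau$. All four variables lie between $0$ and $\deg\tau$, which has bounded second moment. So the exceptional event contributes $o(1)$ to (4), and
$$B_n'(q)\le\mathbb E^\circ\Big[\big(\mathbb E^\circ[h(m)\mid\mathcal G]\big)_+\Big]+o(1)
=\mathbb E^\circ\big[\varphi(p\ell)_+\big]+o(1)=\varphi(\lambda_k)_++o(1).$$
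The first equality is the Poisson approximation of $\mathrm{Bin}(\ell,p)$, which is uniform because $p\ell\le pn=O(1)$. The second follows from (c). Letting $k\to\infty$ proves (5), and hence Proposition A. ∎

## 4. Proof of Proposition B

Let $K$ be a connected core with $m\ge1$ faces. For each $\sigma=\{v_0,\dots,v_d\}\in K$, fix a second face of $K$ through each of its ridges:
$$\sigma_i=\sigma-v_i+w_i,\qquad w_i\notin\sigma,\qquad 0\le i\le d.$$
These are $d+1\ge3$ distinct neighbours of $\sigma$. Put $\eta=1/(10(d+2))$ and $r=\lceil\eta m\rceil$.

### Step 1: many faces are redundant

*There is $D\subset K$ with $|D|=r$ such that $K\setminus D$ is connected and covers every ridge of $K$.*

Take a spanning tree of the adjacency graph of $K$ with the largest possible number $\ell$ of leaves. It has no path $x_1x_2x_3x_4x_5$ of nodes of tree-degree 2. Otherwise $x_3$ has a neighbour $y\ne x_2,x_4$ in the graph, and by symmetry we may assume that the tree path from $x_3$ to $y$ begins $x_3x_4x_5$. Replace the edge $x_4x_5$ by $x_3y$. If $y=x_5$, this gains a leaf. If not, it gains two leaves and loses at most one. Both cases contradict maximality.

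The tree has fewer than $2\ell$ nodes of degree other than 2. They are joined by fewer than $2\ell$ paths, each with at most four inner nodes. Hence $m\le10\ell$.

Order $K$ at random, and call $\sigma$ *late* if it comes after all of $\sigma_0,\dots,\sigma_d$. This has probability $1/(d+2)$, so some order has at least $r$ late leaves. Let $D$ consist of $r$ of them. Removing leaves preserves connectivity, and the earliest face through any ridge is not late. This proves the claim.

### Step 2: counting

We count the possible $K$ by choosing first $K\setminus D$ and then $D$.

A connected set of $t$ faces is specified by a rooted plane tree on $t$ nodes, a face for the root, and a neighbour of its parent for each other node. This gives at most
$$4^t\,n^{d+1}\big((d+1)n\big)^{t-1}\le n^d\big(4(d+1)n\big)^t$$
choices. We use this with $t=m-r$.

The Loomis–Whitney inequality [LW] says that for $A\subset[n]^{d+1}$, the number $|A|^d$ is at most the product of the sizes of the $d+1$ projections of $A$ that forget one coordinate. Suppose $M$ faces have all their ridges in a set of $f$ ridges. Taking for $A$ all orderings of these faces gives $((d+1)!\,M)^d\le(d!\,f)^{d+1}$, and so $M\le f^{1+1/d}$.

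The set $K\setminus D$ covers at most $(d+1)m$ ridges, and these include all ridges of faces in $D$. So the number of choices for $D$ is at most
$$\frac{\big((d+1)^2m^{1+1/d}\big)^r}{r!}\le\big(e(d+1)^2\big)^m\,m^{r/d},$$
where we used $m^r/r!\le e^m$.

Each $K$ is present with probability $(c/n)^m$. Put $C=4e(d+1)^3c$. For $m\le n^d$, the expected number of connected cores with $m$ faces is therefore at most
$$n^d\,C^m\Big(\frac m{n^d}\Big)^{r/d}\le n^d\Big[C\Big(\frac m{n^d}\Big)^{\eta/d}\Big]^m.\tag{6}$$
Choose $\delta\in(0,1)$ with $C\delta^{\eta/d}\le1/2$. The sum of (6) over $n<m\le\delta n^d$ is at most $n^d2^{-n}$. For $m\le n$ the bracket is at most $Cn^{-\eta/d}$, so the sum over $d^2/\eta<m\le n$ is also $o(1)$.

### Step 3: bounded cores

Finitely many isomorphism types remain, those with $m\le d^2/\eta$. A type with $v$ vertices appears with probability $O(n^{v-m})$, so we may assume $v\ge m$.

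Each vertex $v_j\in\sigma$ lies in the $d+1$ faces $\sigma$ and $\sigma_i$, $i\ne j$. Double counting gives $v\le m$. So $v=m$, and these are the only faces through $v_j$.

For $i\ne j$, consider the ridge $\rho=\sigma_i-v_j$. It contains a vertex of $\sigma$, since $d\ge2$. A second face through $\rho$ is therefore among $\sigma,\sigma_0,\dots,\sigma_d$. It is not $\sigma$, which misses $w_i$. It is not $\sigma_l$ for $l\ne i,j$, which misses $v_l$. So it is $\sigma_j$, and $w_i=w_j$.

Thus $\sigma,\sigma_0,\dots,\sigma_d$ form a simplex boundary. No other face meets its vertices, so by connectivity it is all of $K$. ∎

This completes the proof of Theorem 1.

## 5. Further consequences

Throughout, $Y\sim Y_d(n,c/n)$. For $c>c_d^*$ we have $\lambda>x^*$, and $t_c=e^{-\lambda}$ is the smallest positive root of $t=e^{-c(1-t)^d}$. The next two results extend Theorems 1.2 and 1.3 of [LP] to any fixed field.

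**Theorem 3.** *For $c>c_d^*$, the ratio $\beta(Y)/N$ converges in probability to*
$$g(c):=\varphi(\lambda)=ct_c(1-t_c)^d+\frac c{d+1}(1-t_c)^{d+1}-(1-t_c)>0.$$

*Proof.* Changing one face changes $\beta$ by at most 1, so the Efron–Stein inequality gives $\operatorname{Var}\beta(Y)=O(N)$. By Proposition A, it remains to bound the mean from below. As in [AL], we compare the numbers of faces and ridges in a subcomplex.

Let $Z$ consist of those $\sigma\in Y$ whose ridges are all $(k+1)$-deep in $Y\setminus\{\sigma\}$. Let $u_\tau$ be the degree of $\tau$ in $Z$. Rank is at most the number of covered ridges, so
$$\beta(Y)\ge\beta(Z)\ge\sum_\tau\Big(\frac{u_\tau}{d+1}-\mathbf 1_{u_\tau>0}\Big).$$
Write $m_k$ for the variable $m$ of Section 3, Step 2, with $q=1$. Note that $m_{k+1}\le m_k$. If $k+2$ generations of the exploration form a tree, then $u_\tau=m_{k+1}\mathbf 1_{m_k\ge2}$. The summand is then at least
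$$h(m_{k+1})-\mathbf 1_{m_k\ge2}+\mathbf 1_{m_{k+1}\ge2},$$
and it is always at least $-1$. Take expectations, let $n\to\infty$, and then let $k\to\infty$. This gives $\liminf_n\mathbb E\beta(Y)/N\ge\varphi(\lambda)$. ∎

The *shadow* $\mathrm{SH}(Y)$ is the set of faces $\sigma\notin Y$ with $\beta(Y\cup\{\sigma\})>\beta(Y)$.

**Theorem 4.** *A.a.s. $|\mathrm{SH}(Y)|=\Theta(n)$ if $c<c_d^*$, and $|\mathrm{SH}(Y)|=\big((1-t_c)^{d+1}+o(1)\big)\binom n{d+1}$ if $c>c_d^*$.*

*Proof.* We sprinkle, as in [LP]. Add each missing face with probability $\varepsilon/(n-c)$ to obtain $Y'\sim Y_d(n,(c+\varepsilon)/n)$.

Suppose $c+\varepsilon<c_d^*$. The expected number of $(d+2)$-sets with exactly $d+1$ faces in $Y$ is $\Theta(n)$. The expected number of pairs of such sets with $d+1$ common vertices is $O(n^{d+3-(2d+1)})=O(1)$, and other pairs are independent. By Chebyshev's inequality, a.a.s. $\Theta(n)$ shadow faces complete a simplex boundary.

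If there are at least $n$ other shadow faces, then one of them is added with conditional probability at least $1-e^{-\varepsilon}$. The cycle it forms with faces of $Y$ is not a combination of face-disjoint simplex boundaries. By Theorem 1 for $Y'$, there are a.a.s. fewer than $n$ other shadow faces.

Now suppose $c>c_d^*$, and put $W=|\mathrm{SH}(Y)|/(nN)\le1$. By (3), $g'(c)=(1-t_c)^{d+1}/(d+1)$. The differentiation rule gives
$$\frac{\partial}{\partial c}\frac{\mathbb E\beta(Y)}N=\frac1{nN}\sum_\sigma\mathbb P\big(\sigma\in S(Y\cup\{\sigma\})\big)=\frac{\mathbb EW}{1-c/n}.$$
The middle expression increases with $c$, so $\mathbb E\beta(Y)/N$ is convex in $c$. It converges to $g$, and hence $\mathbb EW\to g'(c)$.

A.a.s. $\varepsilon WN+o(N)$ shadow faces are added, and each raises $\beta$ by one. By Theorem 3, for every $\varepsilon>0$ we have a.a.s.
$$W\le\frac{g(c+\varepsilon)-g(c)}{\varepsilon}+o(1).$$
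Hence $\mathbb E(W-g'(c))_+\to0$. Together with the convergence of the mean, this gives $W\to g'(c)$ in probability. ∎

Łuczak and Peled [ŁP] conjectured that there is a.a.s. no torsion away from the critical density. We prove this below the threshold. The use of a bound on the torsion to control large primes follows [HKP] and [M].

**Theorem 5.** *For $c<c_d^*$, a.a.s. $H_{d-1}(Y;\mathbb Z)$ is torsion-free. Hence a.a.s. the simplex boundaries generate $H_d(Y;R)$ for all coefficient rings $R$ simultaneously.*

*Proof.* Fix $c'\in(c,c_d^*)$. Obtain $Y$ from $Y'\sim Y_d(n,c'/n)$ by deleting each face with probability $\theta=1-c/c'$. Put $w=\lfloor\delta n^d\rfloor$, with $\delta$ from Proposition B. A subscript $\pi$ denotes coefficients modulo the prime $\pi$, and a subscript $0$ denotes rational coefficients.

The order of the torsion subgroup of $H_{d-1}(Y';\mathbb Z)$ divides a nonzero minor of the boundary matrix. By Hadamard's inequality it is at most $(d+1)^{N/2}$. Call its prime divisors *bad*. There are $O(N)$ bad primes, and
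$$\beta_\pi(Y')\le\beta_0(Y')+O(N/\ln\pi)$$
uniformly in $\pi$. Apply Proposition A to $\mathbb Q$ and to the finitely many primes below a large constant. It follows that a.a.s. $\beta_\pi(Y')\le\theta w/2$ for every $\pi$.

Condition on such a $Y'$ and fix a bad prime $\pi$. Starting from $Z=Y'$, repeatedly choose an unexamined face of $S_\pi(Z)$, reveal whether it is deleted, and if so remove it from $Z$. Each removal lowers $\beta_\pi(Z)$ by one. If $|S_\pi(Y)|>w$, the process lasts at least $w$ steps. Therefore
$$\mathbb P\big(|S_\pi(Y)|>w\mid Y'\big)\le\mathbb P\big(\mathrm{Bin}(w,\theta)\le\theta w/2\big)\le e^{-\theta w/8}.$$
A union bound covers all bad primes.

For every other prime, $\beta_\pi(Y')=\beta_0(Y')$. Theorem 1 over $\mathbb Q$ then shows that a.a.s. the simplex boundaries of $Y'$ span its cycles modulo all these primes. So $S_\pi(Y)\subset S_0(Y')$, which a.a.s. has at most $w$ faces.

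Thus a.a.s. $|S_\pi(Y)|\le w$ for all primes at once. Proposition B does not involve the field, so every $\beta_\pi(Y)$ equals the number of simplex boundaries, which a.a.s. equals $\beta_0(Y)$. Both claims follow from the universal coefficient theorem. ∎

## References

- [ACGM] P. Ayre, A. Coja-Oghlan, P. Gao, N. Müller, The satisfiability threshold for random linear equations, *Combinatorica* 40 (2020); arXiv:1710.07497.
- [AL] L. Aronshtam, N. Linial, When does the top homology of a random simplicial complex vanish?, *Random Structures Algorithms* 46 (2015), 26–35.
- [ALLM] L. Aronshtam, N. Linial, T. Łuczak, R. Meshulam, Collapsibility and vanishing of top homology in random simplicial complexes, *Discrete Comput. Geom.* 49 (2013), 317–334.
- [BLS] C. Bordenave, M. Lelarge, J. Salez, The rank of diluted random graphs, *Ann. Probab.* 39 (2011), 1097–1121.
- [CF] A. Costa, M. Farber, Large random simplicial complexes, I, *J. Topol. Anal.* 8 (2016), 399–429.
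- [HK] M. Hino, S. Kanazawa, Limit theorems for persistent homology of multiparameter complex processes, arXiv:2610.12197.
- [HKP] C. Hoffman, M. Kahle, E. Paquette, The threshold for integer homology in random $d$-complexes, arXiv:1308.6232.
- [K] S. Kanazawa, Law of large numbers for Betti numbers of homogeneous and spatially independent random simplicial complexes, *Random Structures Algorithms* 60 (2022), 68–105.
- [KW] D. J. Kleitman, D. B. West, Spanning trees with many leaves, *SIAM J. Discrete Math.* 4 (1991), 99–106.
- [LP] N. Linial, Y. Peled, On the phase transition in random simplicial complexes, *Ann. of Math.* 184 (2016), 745–773; arXiv:1410.1281.
- [LP2] N. Linial, Y. Peled, Random simplicial complexes: around the phase transition, arXiv:1609.00914.
- [LW] L. H. Loomis, H. Whitney, An inequality related to the isoperimetric inequality, *Bull. Amer. Math. Soc.* 55 (1949), 961–962.
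- [ŁP] T. Łuczak, Y. Peled, Integral homology of random simplicial complexes, arXiv:1607.06985.
- [M] A. Mészáros, Using dense graph limit theory to count cocycles of random simplicial complexes, arXiv:2509.06559.
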